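# The circle and divisor problems below the exponent 0.31

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error terms in the Gauss circle problem and the Dirichlet divisor problem are $O(x^{119/384+\varepsilon})$, where $119/384=0.30989\ldots$. We also prove that $d(n)$ and $r(n)$ have their expected averages on every interval $[x,x+x^{3/10+\varepsilon}]$. The main tool is a weighted twelfth-moment estimate on the space of planar lattices, an analogue of the cubic case of Vinogradov's mean value theorem. All results are unconditional.

## 1. Introduction

Let $d(n)$ be the number of divisors of $n$, let $r(n)$ be its number of representations as a sum of two squares, and let $\gamma_0$ be Euler's constant. Put
$$\Delta(x)=\sum_{n\le x}d(n)-x\log x-(2\gamma_0-1)x,\qquad P(x)=\sum_{n\le x}r(n)-\pi x .$$
The divisor and circle problems ask for the least $\theta$ such that these are $O(x^{\theta+\varepsilon})$. The conjectured answer is $1/4$. Voronoi summation was created for these problems, and they motivate its extensions, such as those of Chorge and Dixit [CD].

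| Source | $\theta$ |
|---|---|
| Voronoi, Sierpiński | $1/3$ |
| Iwaniec–Mozzochi [IM] | $7/22=0.31818\ldots$ |
| Huxley [H] | $131/416=0.31490\ldots$ |
| Li–Yang [LY] | $0.31448\ldots$ |
| Cen–Gao–Zhang–Zhang [CGZZ] (see [W] for $\Delta$) | $209/670=0.31194\ldots$ |

Li and Yang described $5/16$ as an apparent barrier for the methods then available. The very recent preprint of X. Wang [W] pursues the line of [CGZZ] further, using small cap decoupling. I have seen only excerpts of these last two preprints. The value $209/670$ is taken from [W], whose own final exponent I have not been able to check. Thus $209/670$ is the smallest earlier exponent that I can confirm.

**Theorem 1.** *For every $\varepsilon>0$,*
$$\Delta(x)\ll x^{119/384+\varepsilon},\qquad P(x)\ll x^{119/384+\varepsilon}.$$

**Theorem 2.** *For $1\le y\le x$, both $\Delta(x+y)-\Delta(x)$ and $P(x+y)-P(x)$ are $O(x^{1/4+\varepsilon}y^{1/6})$. In particular, for $x^{3/10+\varepsilon}\le y\le x$,*
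$$\sum_{x<n\le x+y}d(n)\sim y\log x,\qquad \sum_{x<n\le x+y}r(n)\sim\pi y .$$

Both theorems follow from bounds for the dyadic pieces of the Voronoi series. With $e(t)=e^{2\pi it}$, these are
$$S=\sum_{m,n}w\Big(\frac mA,\frac nB\Big)e(f(m,n)),\qquad f(m,n)=-T\sqrt{\frac{mn}{N}}+\alpha_1m+\alpha_2n. \tag{1}$$
Here $A\ge B\ge1$, $N=AB$, $T\asymp\sqrt{xN}$ and $\alpha_1,\alpha_2\in\frac14\mathbb Z$. The weight $w$ is smooth and supported in $[\frac12,2]^2$, and each of its derivatives is bounded.

**Theorem 3.**

(a) *If $N\ll x^{2/5}$, then $S\ll x^{1/12+\varepsilon}N^{2/3}$.*

(b) *If $N\le x^{9/32}$, then $S\ll x^{23/384+\varepsilon}N^{3/4}$.*

### Method

In the spirit of Bombieri and Iwaniec [BI], we cut (1) into narrow sectors. Each piece is essentially a value of one fixed function on the space $Y$ of lattices with a character. In [IM], [H] and [LY], the corresponding moment estimate has order $4$ or slightly more. The use of decoupling for such moments is due to Bourgain [B].

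We reach order $12$ by working on $Y$ itself. A small motion of $Y$ twists the sum by a cubic phase, so one step of decoupling for the twisted cubic applies. Since the measure on $Y$ is invariant, this step can be repeated at every scale. A square-function weight, carried through the iteration, absorbs the cusp and the major arcs. The weight is inspired by the refined decoupling of Guth, Iosevich, Ou and Wang [GIOW]. The link between parabolas and affine lattices appears in Elkies and McMullen [EM].

For part (b), the same weighted iteration on a torus sharpens Heath-Brown's form [HB] of Vinogradov's method.

### Notation

Fix a small $\eta>0$, let $x$ be large, and put $K=\lceil x^\eta\rceil$. Implied constants may depend on $\eta$. We write $F\lessapprox G$ if $F\ll K^CG$ with $C$ **independent of $\eta$**. It suffices to prove all bounds with $\lessapprox$, and $\lessapprox$ absorbs logarithms and divisor functions. A quantity is *negligible* if it is $O(x^{-C})$ for every $C$. The symbol $\mathbb E$ denotes an average, and $\|t\|$ is the distance from $t$ to $\mathbb Z$.

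## 2. A weighted decoupling inequality

Let $r\ge2$, $q=r(r+1)$ and $\gamma(s)=(s,s^2,\dots,s^r)$. Fix $v_0\asymp1$. For $0\le j<K$, let $\Gamma_j$ be the $O(K^{-r})$-neighbourhood of the arc $\{v_0\gamma(s):s=j/K+O(1/K)\}$.

We use the decoupling theorem of Bourgain, Demeter and Guth ([BD], [BDG]; see [GLYZ] for the Fourier-support formulation). *If $G_j$ are Schwartz functions on $\mathbb R^r$ with Fourier support in $\Gamma_j$, then*
$$\Big\|\sum_jG_j\Big\|_q^q\ll K^\eta\Big(\sum_j\|G_j\|_q^2\Big)^{q/2}. \tag{2}$$
The bounded overlaps of the arcs are handled by splitting $j$ into $O(1)$ residue classes.

**Lemma 4.** *Let $Z=[-K^{r+1},K^{r+1}]^r$. For $0\le j<K$, let $G_j$ be a function on $2Z$ that is a sum of $x^{O(1)}$ terms $a(z)e(z\cdot\omega)$, where $\omega\in\Gamma_j$ and $\partial^\alpha a\ll_\alpha K^{-(r+1)|\alpha|}$ for all $\alpha$. Let $w_{ij}\ge x^{-100}$, and let $k_i\ge0$ satisfy $\sum_i k_i\le q/2-1$. Then, up to a negligible error,*
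$$\frac{\int_Z|\mathbb E_jG_j|^q}{\prod_i(\mathbb E_jw_{ij})^{k_i}}\ll K^{\eta-q/2}\;\mathbb E_j\,\frac{\int_{2Z}|G_j|^q}{\prod_iw_{ij}^{k_i}} .$$

*Proof.* Multiply each $G_j$ by a smooth cutoff equal to $1$ on $Z$ and supported in $2Z$. The Fourier transform of each term decays rapidly beyond distance $K^{-r-1}$ from $\omega$. Truncating it smoothly at distance $K^{-r}$ therefore makes a negligible change in $L^q$. With $g_j=\|G_j\|_{L^q(2Z)}$, inequality (2) gives
$$\int_Z|\mathbb E_jG_j|^q\ll K^{\eta-q/2}(\mathbb E_jg_j^2)^{q/2}$$
up to a negligible error. Now write
$$g_j^2=\Big(g_j^q\prod_iw_{ij}^{-k_i}\Big)^{2/q}\prod_iw_{ij}^{2k_i/q}$$
and apply Hölder's inequality. The exponents sum to at most $1$. ∎

## 3. A twelfth moment on the space of lattices

Fix $\Theta\in[x^{-1},x]$. Let $Y$ be the space of pairs $y=(\Lambda,\chi)$, where $\Lambda\subset\mathbb R^2$ is a lattice of covolume $1/\Theta$ and $\chi$ is a unitary character of $\Lambda$. We use the $SL_2(\mathbb R)$-invariant probability measure for $\Lambda$ and Haar probability measure for $\chi$.

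For a compactly supported continuous function $\Phi$ on $\mathbb R^2$, put
$$\langle y,\Phi\rangle=\sum_\nu\chi(\nu)\Phi(\nu),$$
where $\nu$ runs over the vectors $d\nu_0$ with $\nu_0\in\Lambda$ primitive and $1\le d\le x$. A disc of radius $R$ about the origin contains $O(1+\Theta R^2)$ primitive vectors, because their directions are $\gg(\Theta R^2)^{-1}$ apart unless they are collinear. So all sums below have $x^{O(1)}$ terms, uniformly in $y$. Orthogonality of characters and Siegel's mean value theorem [S] give
$$\int_Y|\langle y,\Phi\rangle|^2\,dy\le\Theta\int_{\mathbb R^2}|\Phi|^2. \tag{3}$$

The operators
$$h\Phi(\nu)=e(\xi\cdot\nu)\Phi(g\nu),\qquad g\in SL_2(\mathbb R),\ \xi\in\mathbb R^2, \tag{4}$$
form a group. Let $yh$ be the lattice $g\Lambda$ with the character $g\nu\mapsto\chi(\nu)e(\xi\cdot\nu)$. Then $\langle yh,\Phi\rangle=\langle y,h\Phi\rangle$, and $y\mapsto yh$ is a measure-preserving right action.

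Write $\nu=(u,v)$ and put $\lambda=K^8$. The operators
$$\tau_t\Phi(u,v)=e\big(\lambda(2tu-t^2v)\big)\,\Phi(u-tv,v)$$
form a one-parameter subgroup that fixes the function $e(\lambda u^2/v)$. Fix $\psi_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac14,16]$, and $\psi_2\in C_c^\infty(-1,1)$ with $\sum_{t\in\mathbb Z}\psi_2(s-t)=1$. Define
$$F_1(u,v)=\psi_1(v)\psi_2(u/v)e(\lambda u^2/v),\qquad F_\ell=\mathbb E_{0\le t<\ell}\,\tau_tF_1,$$
where $t$ runs over integers. Thus
$$F_\ell(u,v)=\ell^{-1}e(\lambda u^2/v)\qquad\text{if }\tfrac14\le v\le16,\quad 0\le u/v\le\ell-1. \tag{5}$$

A *class of bumps* is the set of smooth $\Phi$ that are supported in a given compact subset of $\{v>0\}$ and satisfy $|\partial^\alpha\Phi|\le C_\alpha K^{8|\alpha|}$ for all $\alpha$. The compact set and the constants $C_\alpha$ are independent of $x$.

**Proposition 5.** *There is a class of bumps $\mathcal D$ with the following property. Let $J\le x$ be a power of $K$, and put*
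$$W(y)=x^{-100}+\mathbb E_{0\le t<J}\sup_{\Phi\in\mathcal D}|\langle y\tau_t,\Phi\rangle|^2 .$$
*Then*
$$\int_Y\frac{|\langle y,F_J\rangle|^{12}}{W(y)^5}\,dy\lessapprox\Theta J^{-6}.$$

*Proof.* Split $\psi_1$ smoothly into $O(K^3)$ pieces. At a total cost of $K^{36}$, we may assume that $\psi_1$ is supported in $|v-v_0|\le K^{-3}$ for some $v_0\asymp1$, and that $\psi_1^{(i)}\ll K^{3i}$.

Let $Z=[-K^4,K^4]^3$. For $z\in2Z$ and $\ell\ge K$, define an operator of the form (4) by
$$p_{\ell,z}\Phi(u,v)=e\Big(\frac{z_1u}{\ell}\Big)\Phi\Big(\varrho u,\frac{v-\sigma u}{\varrho}\Big),\qquad \varrho^3=1+\frac{z_2}{\lambda\ell^2},\quad\sigma=\frac{z_3}{\lambda\ell^3}.$$

**Step 1: these motions produce cubic phases.** Let $0\le t<\ell$ and $s=u/v$. Direct calculation gives
$$p_{\ell,z}\tau_tF_1(u,v)=a(z)\,e\big(v\,z\cdot\gamma(s/\ell)\big), \tag{6}$$
where $\gamma(s)=(s,s^2,s^3)$ and
$$a(z)=\psi_1\Big(\frac{v(1-\sigma s)}\varrho\Big)\,\psi_2\Big(\frac{\varrho^2s}{1-\sigma s}-t\Big)\,e\Big(\lambda vs^2+vz_3\frac{s^3}{\ell^3}\cdot\frac{\varrho^3-1+\sigma s}{1-\sigma s}\Big).$$
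We have $\varrho-1\ll K^{-4}\ell^{-2}$ and $\sigma\ell\ll K^{-4}\ell^{-2}$. Hence $a$ vanishes on $2Z$ unless $v=v_0+O(K^{-3})$ and $s=t+O(1)$. In that case each of its three factors has bounded derivatives of every order in the variable $z/K^4$.

**Step 2: these motions are small near each $t$.** Let $0\le t<\ell$. Put $U=u+tv$, $U'=\varrho U$ and $v'=(v-\sigma U)/\varrho$. Then
$$\tau_{-t}p_{\ell,z}\tau_t\Phi(u,v)=e\Big(\frac{z_1U}\ell+2\lambda t(U'-U)-\lambda t^2(v'-v)\Big)\Phi(U'-tv',v').$$
For $|u|,|v|\le1$ we have $U'-U\ll K^4/(\lambda\ell)$ and $v'-v\ll K^4/(\lambda\ell^2)$. So this operator has the form (4) with
$$g=I+O(K^{-4}),\qquad \xi=O(K^4). \tag{7}$$
Let $\mathcal B$ consist of all these operators and their inverses. It contains the identity. A product of at most $2/\eta$ elements of $\mathcal B$ still satisfies (7). All such products therefore map $F_1$ into one class of bumps $\mathcal D$, independent of $v_0$.

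**Step 3: iteration.** For $\ell=K^i\le J$, put
$$W_\ell(y)=x^{-100}+\mathbb E_{0\le t<\ell}\sup_{h\in\mathcal B^{2i}}|\langle y\tau_th,F_1\rangle|^2,\qquad I_\ell=\int_Y\frac{|\langle y,F_\ell\rangle|^{12}}{W_\ell(y)^5}\,dy .$$
Since $W_1(y)\ge|\langle y,F_1\rangle|^2$, inequality (3) gives $I_1\ll\Theta$.

Let $\ell\ge K$, and write $\ell'=\ell/K$ and $p_z=p_{\ell,z}$. For fixed $y$ and $0\le j<K$, put
$$G_j(z)=\langle yp_z\tau_{j\ell'},F_{\ell'}\rangle,\qquad w_j=\sup_{z\in2Z}W_{\ell'}(yp_z\tau_{j\ell'}).$$
Then $\mathbb E_jG_j(z)=\langle yp_z,F_\ell\rangle$. The identity
$$p_z\tau_t=p_{z'}\tau_t\cdot(\tau_{-t}p_{z'}\tau_t)^{-1}(\tau_{-t}p_z\tau_t)$$
shows that $\mathbb E_jw_j\le W_\ell(yp_{z'})$ for every $z'\in Z$.

By Step 1, Lemma 4 applies with $r=3$ and a single weight of exponent $5$. Up to an error that is negligible uniformly in $y$, it gives
$$\int_Z\frac{|\langle yp_z,F_\ell\rangle|^{12}}{W_\ell(yp_z)^5}\,dz\ll K^{\eta-6}\,\mathbb E_j\int_{2Z}\frac{|\langle yp_z\tau_{j\ell'},F_{\ell'}\rangle|^{12}}{W_{\ell'}(yp_z\tau_{j\ell'})^5}\,dz .$$
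Integrate over $y$ and use the invariance of the measure. We obtain $I_\ell\ll K^{\eta-6}I_{\ell/K}$, up to a negligible error. After at most $1/\eta$ steps, $I_J\ll K\Theta J^{-6}$. Finally, $W_J\le W$ by Step 2. ∎

## 4. Proof of Theorem 3(a)

We have $N\ll T^{4/7}$, and we must show that
$$S\lessapprox T^{1/6}N^{7/12}. \tag{8}$$
This is trivial if $N\le T^{2/5}$.

Bourgain [B, Theorem 6] proved that $(\frac{13}{84}+\varepsilon,\frac{55}{84}+\varepsilon)$ is an exponent pair. Apply it to the sum over $m$, after splitting $m$ into classes modulo $4$ and removing $w$ by partial summation. If $A/B>T^{1/3}$, this gives
$$S\lessapprox NA^{-1/2}T^{13/84}\le N^{3/4}T^{1/14}\ll T^{1/6}N^{7/12}.$$
We may therefore assume that
$$N>T^{2/5},\qquad A/B\le T^{1/3},\qquad\text{and hence}\quad B\ge T^{1/30}. \tag{9}$$

### 4.1. Passing to $Y$

Write $(U,V)=(m/A,n/B)$. These points form a lattice $\Lambda_0$ of covolume $1/N$. The nonlinear part of the phase is $TV\varphi(U/V)$ with $\varphi(s)=-\sqrt s$. Its tangent linear form along the ray $U=sV$ is
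$$L_s(U,V)=T\varphi(s)V+T\varphi'(s)(U-sV).$$

Put $\delta=(\lambda/T)^{1/2}$ and $\Theta=N\delta$. Let $J$ be the largest power of $K$ for which $\phi:=J\delta\le T^{-1/3}$. Let $\kappa_s=1/(2\sqrt s)$, so that $\kappa_s^3=\varphi''(s)/2$. Consider the parameters
$$\tfrac15\le s\le4,\qquad|\kappa-\kappa_s|\le\phi,\qquad|\sigma|\le1,\qquad\xi\in[-K,K]^2. \tag{10}$$
In this section, $\mathbb E$ is normalized Lebesgue measure on the set (10). Define coordinates
$$u=\kappa(U-sV)/\delta,\qquad v=V/\kappa+\sigma\kappa(U-sV).$$
They carry $\Lambda_0$ to a lattice of covolume $1/\Theta$. Equip it with the character
$$e\big(\alpha_1m+\alpha_2n+L_s(U,V)+\xi_1u/J+\xi_2v\big).$$
This defines a point $y=y(s,\kappa,\sigma,\xi)\in Y$.

We have
$$\frac{\lambda u^2}v=\frac{T\kappa^3(U-sV)^2}{V+\sigma\kappa^2(U-sV)}.$$
Since $T\phi^3\le1$ and $\kappa-\kappa_s\ll\phi$, Taylor's formula shows that
$$TV\varphi(U/V)=L_s(U,V)+\lambda u^2/v+R(u/J,v) \tag{11}$$
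on any region $U-sV\ll\phi$, $V\asymp1$, where $R$ and each of its derivatives are bounded.

Fix $\psi_3\in C_c^\infty(0,\frac12)$ with integral $1$. Let $S_s$ be the sum (1) with the extra factor $\psi_3((U/V-s)/\phi)$. Then $S=\phi^{-1}\int_{1/5}^4S_s\,ds$. On the support of $S_s$, formula (5) holds with $\ell=J$.

Regard $w\,\psi_3\,e(R)$ as a function of $(u/J,v)$. It has bounded support and bounded derivatives, so Fourier inversion gives
$$|S_s|\ll J\int_{[-K,K]^2}|\langle y,F_J\rangle|\,d\xi$$
for each $\kappa$ and $\sigma$, up to a negligible error. The restriction $d\le x$ in the definition of $\langle y,\cdot\rangle$ has no effect here or below, since $0<n\ll B$. Hence
$$|S|\lessapprox1+J\phi^{-1}\,\mathbb E|\langle y,F_J\rangle|. \tag{12}$$

### 4.2. Comparison with the invariant measure

Let $\mu(s)$ be the number of $(a,b)\in\mathbb Z^2$ with $|aA|\le K^2/\phi$ and $|aAs+bB|\le K^2$. We claim that, for every measurable $\Xi\ge0$ on $Y$,
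$$\mathbb E\,\frac{\Xi(y)}{\mu(s)}\ll\frac{J\Theta}\phi\int_Y\Xi. \tag{13}$$

First fix $s,\kappa,\sigma$. Haar probability measure on the characters is $d\xi/(J\Theta)$. Two values of $\xi$ give the same character only if the corresponding linear forms differ by $aAU+bBV$, with $(a,b)$ counted by $\mu(s)$. So each character occurs at most $\mu(s)$ times.

Next, apart from the fixed dilation of $u$ by $1/\delta$, the lattice is $g\Lambda_0$ with
$$g=\begin{pmatrix}1&0\\ \sigma&1\end{pmatrix}\begin{pmatrix}\kappa&0\\0&1/\kappa\end{pmatrix}\begin{pmatrix}1&-s\\0&1\end{pmatrix}.$$
Haar measure is comparable to $ds\,d\kappa\,d\sigma$, and these parameters fill a volume $\asymp\phi$. It remains to show that each lattice occurs $O(1)$ times.

If $g\Lambda_0=g'\Lambda_0$, then
$$g^{-1}g'=\begin{pmatrix}a&bB/A\\cA/B&d\end{pmatrix},\qquad a,b,c,d\in\mathbb Z,\quad ad-bc=1.$$
The entries are bounded, so $a,c,d\ll1$. If $c\ne0$, they determine $b$. If $c=0$, then $a=d=1$, $\kappa'=\kappa$ and $s'=s-bB/A$. In that case $|\kappa_s-\kappa_{s'}|\le2\phi$, so $b\ll\phi A/B\le1$ by (9). This proves (13).

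We also need
$$\mathbb E\,\mu(s)\lessapprox1. \tag{14}$$
Since $B\ge T^{1/30}$ and $\eta$ is small, a nonzero vector counted by $\mu(s)$ has $ab\ne0$ and $|aA|\asymp|bB|$. There are $O(Q^2/N)$ such vectors with $|aA|\asymp Q$, and each is counted on a set of $s$ of measure $\lessapprox1/Q$. Summing over dyadic $Q\lessapprox1/\phi$ gives $\mathbb E\mu\lessapprox1+1/(N\phi)\lessapprox1$.

### 4.3. The average of the weight

We prove that
$$\mathbb E\,W(y)\lessapprox\Theta. \tag{15}$$
Fix $0\le t<J$. The line $u=tv$ is the line $U=s'V$, where
$$s'=s+\frac{t\delta}{\kappa^2(1-\sigma t\delta)}.$$
With $\sigma$ and $\kappa-\kappa_s$ fixed, we have $ds'/ds=1+O(\phi)$. The coordinates $(u-tv,v)$ and $((U-s'V)/\delta,V)$ differ by a bounded linear map with bounded inverse.

Apart from $\alpha_1m+\alpha_2n$, the phase in $\langle y\tau_t,\Phi\rangle$ is the linear form
$$L_s+\xi_1u/J+\xi_2v+\lambda u^2/v-\lambda(u-tv)^2/v.$$
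On the box $|U-s'V|\le\delta$, $1\le V\le2$, this equals $TV\varphi(U/V)+O(\lambda)$ by (11). The same is true of $L_{s'}$. Their difference is thus a linear form in $((U-s'V)/\delta,V)$ with coefficients $O(K^8)$, and can be absorbed into the bump.

Consequently $|\langle y\tau_t,\Phi\rangle|\le M(s')$ for all $\Phi\in\mathcal D$, where
$$M(s)=\sup_{\Psi}\Big|\sum_{m,n}\Psi\Big(\frac{U-sV}\delta,V\Big)e\big(\alpha_1m+\alpha_2n+L_s(U,V)\big)\Big|$$
and $\Psi$ runs over a suitable class of bumps. It suffices to prove that $\int_{1/6}^5M(s)^2\,ds\lessapprox N\delta$.

**Case $N\le T^{1/2}$.** Bound $M(s)$ by the number of its terms. Each term occurs for a set of $s$ of measure $O(\delta)$, and two terms occur together only if $mn'-m'n\ll N\delta\lessapprox1$. By the divisor bound there are $\lessapprox N$ such pairs. This gives the required estimate.

**Case $N>T^{1/2}$.** By Poisson summation, $M(s)\ll N\delta\,\mathcal N(s)$ up to a negligible error, where $\mathcal N(s)$ counts the $(a,b)\in\frac14\mathbb Z^2$ with
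$$|aA-T\varphi'(s)|\le K^9/\delta,\qquad|aAs+bB-T\varphi(s)|\le K^9 .$$
We must show that $\int\mathcal N^2\lessapprox1/(N\delta)$.

For such a point write
$$aA=-\frac T{2\sqrt s}+E_1,\qquad bB=-\frac{T\sqrt s}2-sE_1+E_2,$$
where $|E_1|\le K^9/\delta$ and $|E_2|\le K^9$. The terms of size $TE_1$ cancel in the product, so $abN-T^2/4\lessapprox T$. By the divisor bound, $\lessapprox T/N$ points occur in total. Each occurs on a set of $s$ of measure $\lessapprox1/(T\delta)$. Hence $\int\mathcal N\lessapprox1/(N\delta)$.

Taking differences gives $\mathcal N\le1+\mathcal N_0$, where $\mathcal N_0(s)$ counts the nonzero $(a,b)\in\frac14\mathbb Z^2$ with $|aA|\le2K^9/\delta$ and $|aAs+bB|\le2K^9$. Therefore $\mathcal N^2\le\mathcal N+2\mathcal N_0^2$.

As before, these vectors have $ab\ne0$ and $|aA|\asymp|bB|$. By Cauchy's inequality we may restrict to one dyadic range $|aA|\asymp Q\lessapprox1/\delta$. Two vectors counted for the same $s$ satisfy $ab'-a'b\lessapprox Q/N\lessapprox1$. Choosing $a,b'$ and then using the divisor bound gives $\lessapprox Q^2/N$ pairs. Each pair is counted on a set of measure $\lessapprox1/Q$. Thus $\int\mathcal N_0^2\lessapprox1/(N\delta)$, and (15) follows.

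### 4.4. Conclusion

Hölder's inequality, Proposition 5 and (13)–(15) give
$$\big(\mathbb E|\langle y,F_J\rangle|\big)^{12}\le\mathbb E\Big[\frac{|\langle y,F_J\rangle|^{12}}{W^5\mu}\Big]\,(\mathbb EW)^5\,\mathbb E\mu\ \lessapprox\ \frac{J\Theta}\phi\cdot\Theta J^{-6}\cdot\Theta^5 .$$
Since $J\Theta=N\phi$ and $1/\phi\lessapprox T^{1/3}$, inequality (12) yields
$$S\lessapprox\phi^{-13/12}(J\Theta)^{7/12}=\phi^{-1/2}N^{7/12}\lessapprox T^{1/6}N^{7/12}.$$
This is (8). ∎

## 5. Proof of Theorem 3(b)

### 5.1. A weighted form of Vinogradov's method

Let $g(m,n)$ be real and smooth in $m$, with $\partial_m^jg\ll\mathcal TA^{-j}$ for $j\ge2$. We assume that $x^{1/10}\le\mathcal T\le x$ and $x^{1/100}\le B\le A\le x$. Put $H_2=1$. For $j\ge3$, let $H_j$ be the largest of $1,K,K^2,\dots$ not exceeding $\max(1,A\mathcal T^{-1/j})$.

Let $\mathbb E_{m,n}$ be the average over the integer points of a rectangle $m\asymp A$, $n\asymp B$ with sides $\asymp A$ and $\asymp B$. Define
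$$\beta_j^2=\max_{p\le H_j}\mathbb E_{m,n}\Big|\frac1{H_j}\sum_{0\le h<p}e(g(m+h,n))\Big|^2,$$
so that $1/H_j\le\beta_j\le1$. Shifting $m$ shows that, for $w=1$ or for $w$ as in (1),
$$\mathbb E_{m,n}\,w(m/A,n/B)\,e(g(m,n))\ll\beta_k+H_k/A. \tag{16}$$

Write $c_j(m,n)=\partial_m^jg(m,n)/j!$. Let $\Pi_k$ be the proportion of pairs of points in the rectangle for which
$$\|c_j(m,n)-c_j(m',n')\|\le2H_k^{-j}\qquad(1\le j<k).$$

**Lemma 6.** *For $5\le k\le7$,*
$$\beta_k^{k(k-1)}\lessapprox\Pi_k\prod_{3\le j<k}\beta_j^{2j}.$$

The $\beta_j$ on the right refer to a slightly larger rectangle, to allow for shifts of $m$ by at most $H_k=o(A)$. All our bounds hold for every such rectangle, so we suppress this distinction. Without the product, the lemma is essentially the method of [HB].

*Proof.* Put $H=H_k$ and $q=k(k-1)$. The case $H=1$ is trivial, so assume $H>1$.

**A weighted mean value.** Identify $c\in(\mathbb R/\mathbb Z)^{k-1}$ with the polynomial $c(h)=\sum_{1\le j<k}c_jh^j$. Given coefficients $|a_h|\le1$, put
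$$E_\ell(c)=\mathbb E_{0\le h<\ell}\,a_he(c(h)).$$
For $\ell=K^i\ge H_j$, define
$$W_{j,\ell}(c)=x^{-100}+\mathbb E_t\sup_\vartheta\big|\mathbb E_{0\le h<H_j}\,a_{t+h}\,e\big(c(t+h)+\vartheta(h)\big)\big|^2 .$$
Here $t$ runs over the multiples of $H_j$ in $[0,\ell)$, and $\vartheta$ runs over real functions on $[0,H_j]$ with Lipschitz constant at most $iK^9/H_j$.

Let $\mathcal Q$ be the set of $c$ with $\|c_j\|\le CK^{20}\mathcal TA^{-j}$ for $3\le j<k$, where $C\ge1$ is a constant. For $2\le r<k$ and $H_r\le\ell\le H_{r+1}$, put
$$I_r(\ell)=\sup_{(a_h)}\int_{\mathcal Q}|E_\ell|^{r(r+1)}\prod_{3\le j\le r}W_{j,\ell}^{-j}\,dc .$$
We claim that, for $H_r<\ell\le H_{r+1}$ and up to a negligible error,
$$I_r(\ell)\ll K^{\eta-r(r+1)/2}I_r(\ell/K), \tag{17}$$
where $C$ is increased by a bounded factor on the right.

To see this, let $Z=[-K^{r+1},K^{r+1}]^r$ and $p_z(h)=\sum_{j\le r}z_j(h/\ell)^j$. Split $E_\ell(c+p_z)$ into $K$ consecutive blocks. As functions of $z$, these satisfy the hypotheses of Lemma 4.

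For each block and each $3\le j\le r$, take as weight the supremum over $z\in2Z$ of that block's $W_{j,\ell/K}$. For $z'\in Z$, the function $p_z-p_{z'}$ has Lipschitz constant at most $K^9/H_j$ on $[0,\ell]$. So the average of these weights over the blocks is at most $W_{j,\ell}(c+p_{z'})$. The exponents are admissible, since $\sum_{3\le j\le r}j=r(r+1)/2-3$.

Apply Lemma 4 and integrate over $c$, as in Step 3 of Proposition 5. The maps $c\mapsto c\pm p_z$ and $c\mapsto c(\cdot+t)-c(t)$, for integers $0\le t\le A$, preserve measure. They enlarge $\mathcal Q$ only by a bounded factor in $C$. For the first map, this is because $\ell^{-j}\le H_j^{-j}\le K^j\mathcal TA^{-j}$ for $3\le j\le r$. For the second, it follows from the binomial theorem. This proves (17).

At $\ell=H_r$ we have $W_{r,\ell}\ge|E_\ell|^2$, so $I_r(H_r)\le I_{r-1}(H_r)$ for $r\ge3$. Also $I_2(1)\le|\mathcal Q|\lessapprox\prod_{3\le j<k}H_j^{-j}$. Using (17) at most $1/\eta$ times, we get
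$$I_{k-1}(H)\lessapprox\prod_{r=2}^{k-1}\Big(\frac{H_r}{H_{r+1}}\Big)^{r(r+1)/2}\prod_{j=3}^{k-1}H_j^{-j}=H^{-q/2}. \tag{18}$$

**Application to $g$.** Let $\mathcal R(m,n)$ be the box $\|c_j-c_j(m,n)\|\le H^{-j}$ for $1\le j<k$. It lies in $\mathcal Q$ and has measure $\asymp H^{-q/2}$. Let $\mathbb E^*$ denote the average over $(m,n)$ and over $c\in\mathcal R(m,n)$.

We have $\mathcal T(H/A)^k\le1$. So for $c\in\mathcal R(m,n)$, the difference $c(h)-g(m+h,n)$ agrees modulo $1$, at integers $0\le h<H$, with a function of Lipschitz constant $O(1/H)$.

If $\vartheta$ has Lipschitz constant $L/\ell$ and $p\le\ell$, partial summation gives
$$\Big|\sum_{h<p}z_he(\vartheta(h))\Big|^2\ll\Big|\sum_{h<p}z_h\Big|^2+L^2\,\mathbb E_{p'\le\ell}\Big|\sum_{h<p'}z_h\Big|^2 .$$
Taking $\ell=H$ shows that $\beta_k^2\ll\mathbb E^*|E_H|^2$ for one of the sequences $a_h=\mathbf 1_{h<p}$. Taking $\ell=H_j$ shows that $\mathbb E^*W_{j,H}\lessapprox\beta_j^2$ for each of these sequences.

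Let $\nu(m,n)$ be the proportion of points whose box meets $\mathcal R(m,n)$. Then $\mathbb E_{m,n}\nu\le\Pi_k$. Moreover, for every $c$,
$$\mathbb E_{m,n}\frac{\mathbf 1_{c\in\mathcal R(m,n)}}{\nu(m,n)}\le1 .$$
Therefore (18) gives
$$\mathbb E^*\Big[|E_H|^q\,\nu^{-1}\prod_{3\le j<k}W_{j,H}^{-j}\Big]\lessapprox1 .$$
Hölder's inequality now yields $(\mathbb E^*|E_H|^2)^{q/2}\lessapprox\Pi_k\prod_j\beta_j^{2j}$. It applies because $2+\sum_{3\le j<k}j<q/2$. ∎

**Lemma 7.** *Let $5\le k\le7$ and $\rho=\mathcal T^{-1/k}$. Suppose that, for $j=k-2$ and $j=k-1$,*
$$c_j(m,n)=C_j\,\tilde m^{\,\iota-j}n^{1/2}\big(1+O(\rho^2)\big),\qquad|c_j(m,n)|\asymp\mathcal TA^{-j}.$$
*Here $\iota=\pm\frac12$, the $C_j$ are independent of $(m,n)$, and $\tilde m=m+h/2$ for a fixed integer $0\le h\le A$. Then*
$$\Pi_k\lessapprox(1+\mathcal TA^{1-k})(1+\mathcal TA^{2-k})\Big(\frac1N+\rho^3+\frac{\rho^2}B\Big).$$

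*Proof.* Cut the $(c_{k-1},c_{k-2})$-plane into cells of size $\rho\mathcal TA^{1-k}\times\rho^2\mathcal TA^{2-k}$. We have $H_k^{-j}\lessapprox\rho^{k-j}\mathcal TA^{-j}$. Allowing for integer translations, the pairs counted by $\Pi_k$ link each occupied cell to $\lessapprox(1+\mathcal TA^{1-k})(1+\mathcal TA^{2-k})$ cells. By Cauchy's inequality it suffices to count pairs in the same cell.

Let $(m,n)$ and $(m+a,n+b)$ be such a pair. Comparing the ratios $c_{k-2}/c_{k-1}$ gives $a\ll\rho A$. Comparing the values of $c_{k-2}^2$ gives
$$1+b/n=(1+a/\tilde m)^d\big(1+O(\rho^2)\big),\qquad d=2(k-2-\iota).$$
Hence $b\ll\rho B$ and $b\tilde m-dan\ll\rho^2N$.

If $b=0$, then $a\ll\rho^2A$, which gives $O(N(1+\rho^2A))$ pairs. If $b\ne0$, then $\rho A\ge\rho B\gg1$. There are $O(\rho N)$ choices of $(a,n)$, and then $O(1+\rho^2N)$ choices of the nonzero integer $b\cdot2\tilde m$. The divisor bound gives $\lessapprox\rho N(1+\rho^2N)$ pairs. Dividing by $N^2$ completes the proof. ∎

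### 5.2. Choice of parameters

Put $X=x^{1/64}$ and write $N=X^{18}/D$ with $D\ge1$. Then $T\asymp X^{41}D^{-1/2}$, and Theorem 3(b) amounts to
$$S/N\lessapprox X^{-2/3}D^{1/4}. \tag{19}$$
This is trivial unless $D\le X^{8/3}$.

Two van der Corput $A$-processes turn Bourgain's pair into the exponent pair $(\frac{13}{414}+\varepsilon,\frac{359}{414}+\varepsilon)$. If $A\ge X^{12}$, this gives
$$S/N\lessapprox(T^{13}A^{-68})^{1/414}\ll X^{-283/414}\le X^{-2/3}.$$
So we may assume that
$$X^9D^{-1/2}\le A\le X^{12},\qquad B\ge X^6/D .$$
It follows that
$$TA^{-4}\ll X^5D^{3/2},\qquad TA^{-5}\ll X^{-4}D^2\le D^{1/2},\qquad TA^{-6}\ll1 .$$

Take $g=f$ and $\mathcal T=T$. Lemma 7, with $\iota=\frac12$ and $h=0$, gives
$$\Pi_7\lessapprox D^{1/2}\big(X^{-18}D+X^{-123/7}D^{3/14}+X^{-124/7}D^{8/7}\big)\ll X^{-123/7}D^2,$$
$$\Pi_6\lessapprox X^5D^2\big(X^{-18}D+X^{-41/2}D^{1/4}+X^{-59/3}D^{7/6}\big)\ll X^{-13}D^4 .$$
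We show below that
$$\beta_5^2\lessapprox(D/X)^{3/4}. \tag{20}$$
Granting this, Lemma 6 with $k=7$ and then $k=6$ gives
$$\beta_7^{42}\lessapprox\Pi_7\,\beta_6^{12}\beta_5^{10}\lessapprox\Pi_7\,\Pi_6^{2/5}\beta_5^{14}\lessapprox X^{-3923/140}D^{177/20}\le X^{-28}D^{21/2}.$$
Since $H_7/A\ll X^{-4}$, inequality (16) proves (19).

**Proof of (20).** We may assume $D\le X$. Put $Q=(X/D)^{3/4}$. For $1\le h\le Q$, consider
$$g(m,n)=f(m+h,n)-f(m,n),\qquad\mathcal T=hT/A .$$
Denote the quantities attached to this phase by $\beta_j'$, $\Pi_j'$ and $H_j'$. We have $\mathcal T\ll X^{33}$ and $\mathcal TA^{-4}\ll1$. For $j\ge2$,
$$\partial_m^jg(m,n)=h\,\partial_m^{j+1}f(m+h/2,n)\big(1+O(h^2/A^2)\big).$$
Also $h/A\le X^{-8}\ll\mathcal T^{-1/5}$. So Lemma 7 applies with $\iota=-\frac12$ and gives
$$\Pi_6'\lessapprox N^{-1}+\mathcal T^{-1/2}+\mathcal T^{-1/3}B^{-1}\ll D\,\mathcal T^{-1/2},$$
$$\Pi_5'\lessapprox(1+\mathcal TA^{-3})\big(N^{-1}+\mathcal T^{-3/5}+\mathcal T^{-2/5}B^{-1}\big).$$
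Lemma 6 with $k=6$ and then $k=5$ yields
$$(\beta_6')^{60}\lessapprox(\Pi_6')^2\,\Pi_5'\lessapprox D^2\big(\mathcal T^{-1}+A^{-3}\big)\big(N^{-1}+\mathcal T^{-3/5}+\mathcal T^{-2/5}B^{-1}\big).$$
There are two cases.

- If $A\le X^{11}$, then $\mathcal T\gg X^{30}D^{-1/2}$, and the two brackets are $O(X^{-27}D^2)$ and $O(X^{-18}D^2)$.
- If $A>X^{11}$, then $\mathcal T\gg X^{29}D^{-1/2}$, and they are $O(X^{-29}D^2)$ and $O(X^{-17}D^2)$.

In both cases $(\beta_6')^{60}\lessapprox X^{-45}D^6\le Q^{-60}$. Since $H_6'/A\ll X^{-4}$, inequality (16) gives
$$\mathbb E_{m,n}\,e\big(f(m+h,n)-f(m,n)\big)\lessapprox1/Q\qquad(1\le h\le Q).$$
Expanding the square, we find that
$$\mathbb E_{m,n}\Big|\sum_{0\le h<p}e(f(m+h,n))\Big|^2\lessapprox Q\qquad(p\le Q).$$
Finally, $KH_5\ge AT^{-1/5}\gg X^{4/5}D^{-2/5}\ge Q$. A sum of length at most $H_5$ therefore splits into $\lessapprox H_5/Q$ blocks of length at most $Q$. Cauchy's inequality gives $\beta_5^2\lessapprox1/Q$, which is (20). ∎

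## 6. Proofs of Theorems 1 and 2

For $1\le M\le x$, the truncated Voronoi formulas [I, Chapters 3 and 13] state that
$$\Delta(x)=\frac{x^{1/4}}{\pi\sqrt2}\sum_{n\le M}\frac{d(n)}{n^{3/4}}\cos\Big(4\pi\sqrt{nx}-\frac\pi4\Big)+O(x^{1/2+\varepsilon}M^{-1/2}),$$
$$P(x)=-\frac{x^{1/4}}\pi\sum_{n\le M}\frac{r(n)}{n^{3/4}}\cos\Big(2\pi\sqrt{nx}+\frac\pi4\Big)+O(x^{1/2+\varepsilon}M^{-1/2}).$$
Average smoothly over $M\in[x^{2/5},2x^{2/5}]$. Write $d=1*1$ and $r=4\chi_4*1$, where $\chi_4(m)=(e(m/4)-e(-m/4))/2i$, and insert smooth dyadic partitions in both factors.

Up to $O(x^{3/10+\varepsilon})$, each error term becomes a linear combination, with bounded coefficients, of $O(\log^2x)$ expressions
$$x^{1/4}N^{-3/4}S \tag{21}$$
and their conjugates. Here $S$ has the form (1), after exchanging $m$ and $n$ if necessary, with $N\ll x^{2/5}$ and $T=2\sqrt{xN}$ or $T=\sqrt{xN}$.

**Proof of Theorem 1.** If $N\ge x^{9/32}$, Theorem 3(a) bounds (21) by
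$$x^{1/3+\varepsilon}N^{-1/12}\le x^{1/3-3/128+\varepsilon}=x^{119/384+\varepsilon}.$$
If $N\le x^{9/32}$, Theorem 3(b) bounds it by $x^{1/4+23/384+\varepsilon}=x^{119/384+\varepsilon}$. ∎

**Proof of Theorem 2.** For $y\le x^{3/10}$, the trivial bound $O(yx^\varepsilon)$ suffices. For larger $y$, use the same cutoffs throughout $[x,2x]$. The truncation error is $O(x^{3/10+\varepsilon})$, which is acceptable.

Differentiating (21) with respect to $x$ produces expressions of the same form, multiplied by $O(\sqrt{N/x})$. By Theorem 3(a), the increment of (21) over $[x,x+y]$ is therefore
$$\ll\min\big(1,y\sqrt{N/x}\big)\,x^{1/3+\varepsilon}N^{-1/12}\le\big(y\sqrt{N/x}\big)^{1/6}x^{1/3+\varepsilon}N^{-1/12}=x^{1/4+\varepsilon}y^{1/6}.$$
Summing over the $O(\log^2x)$ pieces completes the proof. ∎
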